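# The non-archimedean Bass–Quillen conjecture and homotopy invariance of continuous K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth affinoid space over any non-archimedean field. We prove that every vector bundle on $X\times\mathbb B^1$ becomes constant on a smaller disc whose radius depends only on $X$. This settles the non-archimedean Bass–Quillen problem of Kerz, Saito and Tamme in all ranks. We also prove, without resolution of singularities, that continuous K-theory is $\mathbb A^1$-invariant on smooth rigid spaces, and on regular adic spaces with quasi-excellent finite-dimensional rings of definition. Dahlhausen, Yaylali and Zhou conjectured this for all regular analytic adic spaces. We show that it fails if quasi-excellence is dropped.

## 1. Introduction

Let $K$ be a field, complete for a non-trivial non-archimedean absolute value. Fix $\pi\in K$ with $0<|\pi|<1$. Write $\mathrm{Vec}_r(A)$ for the set of isomorphism classes of projective $A$-modules of rank $r$. As an analogue of the Bass–Quillen conjecture, Kerz, Saito and Tamme asked [KST1, Question 3] whether
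$$\mathrm{Vec}_r(A)\longrightarrow \text{“lim”}_{t\mapsto\pi t}\ \mathrm{Vec}_r(A\langle t\rangle)\tag{1}$$
is a pro-isomorphism for every smooth affinoid $K$-algebra $A$. An example of Gerritzen shows that shrinking the disc is necessary, even for $r=1$.

The corresponding problem in higher K-theory is whether
$$K^{\rm cont}(A)\longrightarrow \text{“lim”}_{t\mapsto\pi t}\ K^{\rm cont}(A\langle t\rangle)\tag{2}$$
is a weak equivalence of pro-spectra. Dahlhausen, Yaylali and Zhou conjecture this for every regular analytic adic space $\operatorname{Spa}(A,A^+)$ [DYZ, §4.4]. Their representability theorem is conditional because (2) was not known.

The best previous results known to us are these.

* Projective modules over $K\langle t_1,\dots,t_n\rangle$ are free (Lütkebohmert [Lü]).
* The map (1) is a pro-isomorphism for $r=1$ ([KST1], building on Gerritzen and Bartenwerfer). Its analogue for $K_0$ holds if $K$ is discretely valued and $A$ has a regular model [KST1]. For $r\ge2$ the question was open even in residue characteristic zero.
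* The map (2) is a weak equivalence if a noetherian ring of definition has a resolution of singularities that is an isomorphism over $\operatorname{Spec}A$ [KST2]. The same holds for local Tate pairs with $A^+$ bounded [DYZ]. Kim [Ki] studies a variant for the algebraic affine line under a good reduction hypothesis.

We prove the following.

**Theorem A.** *Let $A$ be a smooth affinoid algebra over any $K$. There is an integer $N$, depending only on $A$, such that for every finitely generated projective $A\langle t\rangle$-module $P$, the base change of $P$ along $t\mapsto\pi^Nt$ is isomorphic to $(P/tP)\otimes_AA\langle t\rangle$. In particular, (1) is a pro-isomorphism for every $r$.*

The main step applies to much more general invariants.

**Theorem B.** *For $A$ as above there is an integer $a$ with the following property. For every strictly $\mathbb A^1$-invariant sheaf $M$ over the prime field and every $i\ge2$, the substitutions $t\mapsto\pi^at$ and $t\mapsto0$ induce the same endomorphism of $H^i(\operatorname{Spec}A\langle t\rangle,M)$.*

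For example, Milnor K-theory sheaves give pro-homotopy invariance of Chow groups.

**Theorem C.** *The map (2) is a weak equivalence if either*

*(a) $A$ is a smooth affinoid algebra over any $K$, or*

*(b) $A$ is a regular complete Tate ring, with pseudo-uniformiser $\pi$, having a quasi-excellent noetherian ring of definition of finite dimension.*

Consequently continuous and analytic K-theory agree for these rings. The representability theorem of [DYZ] becomes unconditional over every base as in (b), for instance over every $p$-adic field (Corollary 7.3).

**Theorem D.** *There is a complete Tate ring $A$, with a two-dimensional noetherian ring of definition and regular adic spectrum, for which (2) is not an isomorphism on $\pi_0$.*

**Method.** The rescalings that act trivially on a functor form an ideal of $A^\circ$, as in Quillen's patching argument. This ideal is stable under automorphisms of $A$, so it is open as soon as it is nonzero. We find a nonzero element by transferring classes to a polydisc, where cohomology vanishes. No transfers on $M$ are assumed: in degree at least two, general position supplies them. This proves Theorem B.

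Theorem A follows by obstruction theory, once the twist by the determinant is controlled (§5). Theorem C is proved independently, using singularity categories and a uniform boundedness argument.

**Conventions.** We write $T_n=K\langle x_1,\dots,x_n\rangle$, $\mathbb B^n=\operatorname{Sp}T_n$, and $(-)^\circ$ for power-bounded elements. Standard facts on affinoids are in [BGR]. A smooth affinoid algebra is a finite product of domains. So in §§2–6, $A$ is a smooth affinoid domain of dimension $d$, and $X=\operatorname{Sp}A$. A *model* of $A$ is a subring $R$, topologically of finite type over $K^\circ$, with $R[1/\pi]=A$.

## 2. Two lemmas on smooth affinoids

**Lemma 2.1.** *Let $R$ be a model of $A$. There is a morphism $\rho:X\times\mathbb B^q\to X$ such that:*

1. *$\rho(x,0)=x$, and the derivative of $\rho$ along $\mathbb B^q$ is everywhere surjective;*
2. *for $v\in(K^\circ)^q$, the map $\rho_v=\rho(-,v)$ induces an automorphism of $R$.*

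*For any such $\rho$ and any nonzero $g\in A$, the elements $\rho_v^*g$ generate the unit ideal of $A$.*

Following Gromov, we call $\rho$ a *spray*. If $\rho$ is a spray, so is $\rho(x,\pi^mv)$.

*Proof.* Choose a surjection $T_q^\circ\to R$, and write $A=T_q/I$ with $I=(f_1,\dots,f_m)$. The conormal sequence splits, so there are $e_1,\dots,e_q\in I$ with $f_i+\sum_je_j\partial_jf_i\in I^2$. Put $\Phi(\xi)=\xi+e(\xi)$. There is a constant $c$ such that, for $\xi\in R\langle v\rangle^q$ with $\|f(\xi)\|$ small,
$$\|\Phi(\xi)-\xi\|\le c\|f(\xi)\|,\qquad\|f(\Phi(\xi))\|\le c\|f(\xi)\|^2 .$$
For large $n$, the iterates of $\Phi$ on $x+\pi^nv$ therefore converge to a morphism $\rho$ with $\rho(x,0)=x$ and $\rho\equiv x$ modulo $\pi R\langle v\rangle$. This congruence gives (2).

At a point of $X$, the map $d\Phi$ is a projector onto the tangent space of $X$. So the derivative of $\rho$ in $v$ is surjective along $v=0$. The locus where it is not surjective is Zariski closed, and becomes empty after shrinking $\mathbb B^q$.

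Finally, let $x\in X$. The map $A\to\kappa(x)\langle v\rangle$ given by $\rho(x,-)$ is flat, so the image of $g$ is nonzero. A nonzero convergent power series cannot vanish on all of $(K^\circ)^q$. Hence some $\rho_v^*g$ does not vanish at $x$. ∎

**Lemma 2.2.** *Let $R$ be a model of $A$ and put $T=T_d$. There are a finite injection $T^\circ\to R$, an element $\theta\in R$ with minimal polynomial $f\in T^\circ[u]$, and a nonzero $h\in\pi T^\circ$, such that $A[1/h]=T[1/h][u]/(f)$ is étale over $T[1/h]$.*

*Proof.* Take a Noether normalisation of $R$, given by $\varphi_1,\dots,\varphi_d$. Take $a_i\in R$ with $da_1\wedge\dots\wedge da_d\ne0$. For $c\in\pi K^\circ$, the elements $\varphi_i+ca_i$ again give a Noether normalisation, since nothing changes modulo $\pi$. For all but finitely many $c$, the wedge of their differentials is nonzero. The extension of fraction fields is then separable. Choose a primitive element $\theta$, and then $h$. ∎

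## 3. Strictly invariant sheaves on regular schemes

Let $k$ be the prime field of $K$. In §§3, 4 and 6, regular schemes are noetherian $k$-schemes of finite dimension.

Let $M$ be a *strictly $\mathbb A^1$-invariant sheaf*: a Nisnevich sheaf of abelian groups on smooth $k$-schemes, all of whose cohomology presheaves are $\mathbb A^1$-invariant. By Popescu's theorem, a regular $k$-algebra is a filtered colimit of smooth ones. We extend $M$ to regular schemes by these colimits. Cohomology, with or without supports, commutes with them. Zariski and Nisnevich cohomology agree, because they do on smooth schemes [Mo, Ch. 5].

If $\mathbb G_m$ acts on $M$ and $L$ is a line bundle, let $M(L)$ be the twist of $M$ by $L$. It is Zariski locally isomorphic to $M$.

**Lemma 3.1.** *Let $S$ be regular and $Z\subset S$ a reduced closed subscheme. With coefficients in $M(L)$:*

1. *$H^i_Z(S)\cong H^i_{\mathbb A^1_Z}(\mathbb A^1_S)$.*
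2. *$H^i_Z(S)=0$ for $i<\operatorname{codim}Z$. Every class in $H^i(S)$ lifts to a class with support in codimension $\ge i$.*
3. *If $S'\to S$ is a flat morphism of regular schemes which is an isomorphism over $Z$, then $H^i_Z(S)\cong H^i_Z(S')$.*

*Proof.* Part (1) follows from the smooth case by colimits and Mayer–Vietoris.

Let $O$ be a regular local ring with residue field $\kappa$ and regular parameters $x_1,\dots,x_c$. Write $O$ as a colimit of local rings $O_\alpha$ of smooth schemes, along local maps, with $x_j\in O_\alpha$. The $x_j$ are part of a regular system of parameters of $O_\alpha$. Since $k$ is perfect, they cut out an essentially smooth subscheme with trivialised normal bundle.

By homotopy purity [Mo, Ch. 5], $H^i_{(x)}(O_\alpha,M)$ is $M_{-c}(O_\alpha/(x))$ for $i=c$, and zero otherwise. Here $M_{-c}$ is the $c$-fold contraction. Hence the local cohomology of $O$ is $M_{-c}(\kappa)$, placed in degree $c$. This identification is natural for local maps carrying regular parameters to regular parameters. Parts (2) and (3) now follow from the coniveau spectral sequence. ∎

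A *polydisc algebra* over $A$ is an algebra $A\langle y_1,\dots,y_m\rangle$ with $m\ge0$.

**Lemma 3.2.** *Let $h\in A$ and $L\in\operatorname{Pic}A$. Let $g_0,g_1:B\to B'$ be $A$-algebra maps between polydisc algebras, congruent modulo $h$. Then they induce the same map on $H^i_{V(h)}(-,M(L))$.*

*Proof.* We first recall why the flat map $A\to B$ is regular. A finite extension of a residue field of $A$ is the fraction field of a domain $A'$ finite over $A$. Affinoid algebras are excellent, so $A'[1/g]$ is regular for some $g\ne0$. Then $A'\langle y\rangle[1/g]$ is regular, as one checks at maximal ideals. Thus the fibres of $A\to B$ are geometrically regular.

By Popescu's theorem, a given class therefore comes from a smooth $A$-algebra $B_0\to B$. The formula $(1-\lambda)g_0+\lambda g_1$ defines an $A$-algebra map
$$B_0\to B'[\lambda]/(h\lambda(1-\lambda)).$$
By [St, Tag 07M7] it lifts to a map $B_0\to B''$, where $B'[\lambda]\to B''$ is étale and is an isomorphism modulo $h\lambda(1-\lambda)$.

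By Lemma 3.1(1) and (3), the map $B'\to B''$ induces an isomorphism on $H^i_{V(h)}$. The two retractions $B''\to B'$ given by $\lambda=0$ and $\lambda=1$ both induce its inverse. Their composites with $B_0\to B''$ are $g_0$ and $g_1$. ∎

## 4. Proof of Theorem B

### The patching ideal

Let $F$ be a functor from polydisc algebras over $A$ to abelian groups. Let $J(F)$ be the set of $b\in A^\circ$ such that
$$\alpha(t+bs)=\alpha(t)\quad\text{in }F(B\langle t,s\rangle)$$
for every polydisc algebra $B$ and every $\alpha\in F(B\langle t\rangle)$. If $b\in J(F)$, then changing one variable at a time gives $\alpha(bt_1,\dots,bt_m)=\alpha(0)$ for all $\alpha\in F(A\langle t_1,\dots,t_m\rangle)$.

**Lemma 4.1.** *$J(F)$ is an ideal of $A^\circ$. If $F'\to F\to F''$ is exact, then $J(F')J(F'')\subset J(F)$.*

*Proof.* Stability under multiplication by $c\in A^\circ$ follows from the substitution $s\mapsto cs$. For $b,b'\in J(F)$ we have $\alpha(t+bs+b's')=\alpha(t+bs)=\alpha(t)$. Putting $s'=s$ gives $b+b'\in J(F)$.

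Now let $b'\in J(F')$ and $b''\in J(F'')$. The class $\beta(s)=\alpha(t+b''s)-\alpha(t)$ dies in $F''$, so it comes from $F'$. Hence $\beta(b's)=\beta(0)=0$. ∎

Fix coefficients $M(L)$ and an element $h\in A^\circ$. Let $F^i$, $F^i_{V(h)}$ and $F^i_{D(h)}$ send $B$ to $H^i(B)$, $H^i_{V(h)}(B)$ and $H^i(B[1/h])$ respectively. Lemma 3.2 gives $h\in J(F^i_{V(h)})$ for all $i$. The localisation sequence then gives
$$h\,J(F^i_{D(h)})\subset J(F^i),\qquad h\,J(F^i)\subset J(F^i_{D(h)}).\tag{3}$$

**Lemma 4.2.** *$H^i(T_n,M)=0$ for $i>0$. Hence, if the base $A$ is a Tate algebra and the coefficients are $M$, then $h\in J(F^i_{D(h)})$ for $i>0$.*

*Proof.* We use the classical Weierstrass argument, by induction on $n$. A class of positive degree vanishes at the generic point, so it is supported on $V(g)$ for some $g\neq0$. After a change of coordinates we may take $g$ to be a Weierstrass polynomial in $x_n$. The map $T_{n-1}[x_n]\to T_n$ is flat, and is an isomorphism modulo $g$. By Lemma 3.1 the class comes from $H^i(T_{n-1}[x_n],M)=H^i(T_{n-1},M)=0$. The second assertion follows from (3). ∎

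### Transfers in general position

Fix $i$. Let $p:S'\to S$ be a finite étale morphism of regular schemes, and let $Z\subset S'$ be a reduced closed subscheme. Let $\Sigma\subset S$ be the image of the part of $Z\times_SZ$ lying off the diagonal. It is closed, because the diagonal of $S'\times_SS'$ is open and closed. Call $Z$ *general* if $\operatorname{codim}\Sigma\ge i+2$.

Over $S\smallsetminus\Sigma$, the map $Z\to S$ is finite, unramified and radicial, so it is a closed immersion. Over this open set we therefore have $p^{-1}(pZ)=Z\sqcup Z'$, and Lemma 3.1(3) applies to $S'\smallsetminus Z'\to S$. For general $Z$ we obtain a map
$$\operatorname{tr}:H^i_Z(S',M)\to H^i_{pZ}(S\smallsetminus\Sigma,M)\to H^i(S\smallsetminus\Sigma,M)\cong H^i(S,M).$$
The last isomorphism is Lemma 3.1(2). The following properties can be checked away from $\Sigma$, where they are immediate from excision.

* $\operatorname{tr}$ commutes with any base change to a regular scheme for which the preimage of $Z$ is again general.
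* $\operatorname{tr}$ is additive with respect to disjoint decompositions of $S'$.
* If $S'=S$, then $\operatorname{tr}$ forgets supports.

**Theorem 4.3.** *There is an integer $a$ such that $\pi^a\in J(\operatorname{Pic})$ and $\pi^a\in J(H^i(-,M))$ for all $M$ and all $i\ge2$.*

This contains Theorem B.

*Proof.* Take $T,\theta,f,h$ as in Lemma 2.2, and put $Y=\operatorname{Sp}T$. Write
$$f(u)=(u-\theta)g(u),\qquad g(u)=\sum_{j=0}^{n-1}b_ju^j\in A^\circ[u],\qquad\delta=g(\theta)\ne0 .$$
We claim that $h^2\delta$ lies in all the ideals in the statement. Their intersection is stable under the $K$-automorphisms of $A$. By Lemma 2.1, the claim therefore implies that it contains a power of $\pi$.

Let $i\ge2$. Put $V=\operatorname{Sp}A\langle y,t\rangle$, where $y$ is a tuple of variables, and let $\alpha\in H^i(\mathcal O(V),M)$. We will show that
$$\alpha(t+h\delta s)=\alpha(t)\quad\text{after inverting }h.\tag{4}$$
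The claim then follows from Lemma 4.1, applied to $F^i_{V(h)}\to F^i\to\operatorname{im}(F^i\to F^i_{D(h)})$.

*Step 1: a family over a polydisc.* Lift $\alpha$ to a class with support in a closed set $W$ of codimension $\ge i$. Choose a spray $\rho:V\times\mathbb B^q\to V$. Let $\Pi$ be the polydisc with coordinates $y,t,s,z_0,\dots,z_{n-1},v,w$, where $v,w\in\mathbb B^q$. Define
$$\Psi:X\times\Pi\to V,\qquad\Psi=\rho\Big(\big(x,\ y,\ t+s\textstyle\sum_jz_j\theta(x)^j\big),\ v+\theta(x)w\Big).$$
Put $S=\operatorname{Spec}\mathcal O(Y\times\Pi)[1/h]$ and $S'=\operatorname{Spec}\mathcal O(X\times\Pi)[1/h]$. Then $S'\to S$ is the finite étale cover defined by $f$.

We check that $\Psi^{-1}W\subset S'$ is general. Consider
$$(\Psi,\Psi):(X\times_YX)\times\Pi\to V\times V$$
at a point with $h\neq0$ lying off the diagonal. The source is smooth there, and the two values $\theta_1,\theta_2$ of $\theta$ are distinct. So the linear map $(v,w)\mapsto(v+\theta_1w,v+\theta_2w)$ is invertible. The derivative of $(\Psi,\Psi)$ in the directions $(v,w)$ is therefore surjective, and $(\Psi,\Psi)$ is flat at this point. Since $W\times W$ has codimension $\ge2i$, we get
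$$\operatorname{codim}\Sigma\ge2i\ge i+2.$$

We may thus define $\beta=\operatorname{tr}(\Psi^*\alpha)\in H^i(S,M)$. By Lemma 4.2, the substitutions $s\mapsto hs$ and $s\mapsto0$ have the same effect on $\beta$.

*Step 2: pulling back to $X$.* Let $\Pi'$ be the polydisc with coordinates $y,t,s,v,w$, and put $S_1=\operatorname{Spec}\mathcal O(X\times\Pi')[1/h]$. For $\epsilon\in\{0,1\}$, define $\lambda_\epsilon:S_1\to S$ by the map $X\to Y$ and the substitutions
$$z_j\mapsto b_j,\qquad s\mapsto\epsilon hs.$$
By Step 1, $\lambda_1^*\beta=\lambda_0^*\beta$. The variables $v,w$ are untouched, so the argument of Step 1 shows that the support remains general after both base changes.

For either value of $\epsilon$,
$$S'\times_SS_1=\operatorname{Spec}\mathcal O(S_1)[u]/(f)=S_1\sqcup S_2,$$
where $u=\theta$ on $S_1$ and $g(u)=0$ on $S_2$. The sum $\sum z_j\theta(x)^j$ in the definition of $\Psi$ becomes $g(u)$.

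On $S_2$, the map to $V$ is therefore independent of $\epsilon$. On $S_1$ it is
$$\Psi_\epsilon=\rho\big((x,\ y,\ t+\epsilon h\delta s),\ v+\theta w\big).$$
The contributions of $S_2$ to $\lambda_0^*\beta$ and $\lambda_1^*\beta$ are equal, so $\Psi_1^*\alpha=\Psi_0^*\alpha$ in $H^i(S_1,M)$. Restricting this equality to $v=w=0$ gives (4).

For $\operatorname{Pic}=H^1(-,\mathbb G_m)$, use the same argument with the norm of line bundles in place of $\operatorname{tr}$. No general position is needed there. ∎

For $L\in\operatorname{Pic}A$, let $\mathfrak c(L)\subset A^\circ$ be the ideal generated by the elements $h^2$, where $h\in A^\circ$ and $L$ is trivial over $A[1/h]$.

**Corollary 4.4.** *For $i\ge2$ we have $\pi^a\mathfrak c(L)\subset J(H^i(-,M(L)))$.*

*Proof.* For $h$ as above, $M(L)\cong M$ over $D(h)$. Apply the second inclusion in (3) to $M$, and then the first to $M(L)$. ∎

## 5. Line bundles are bounded modulo $r$

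**Proposition 5.1.** *For every $r\ge1$ there is an integer $b$ such that every class in $\operatorname{Pic}(A)/r$ contains a line bundle $L$ with $\pi^b\in\mathfrak c(L)$.*

*Proof.* If the proposition fails, it fails on a countable set of line bundles. These, together with $A$, are defined over a complete subfield of $K$ with a countable dense subset. So we may assume that $K$ has a countable dense subset.

Let $C$ be the completed algebraic closure of $K$. It is a $K$-Banach space of countable type. It is therefore finite-dimensional or isomorphic to the space $c_0(K)$ of null sequences [BGR, §2.7–2.8].

*Step 0: a reduction.* Fix $T\subset A$ as in Lemma 2.2. Extend the supremum norm to $\operatorname{Frac}A$ by $|x/x_0|=|x|/|x_0|$, for $x\in A$ and $0\neq x_0\in T$. Let $\operatorname{Div}A$ be the group of invertible fractional ideals. For $I\in\operatorname{Div}A$, let $\mathfrak t(I)\subset A^\circ$ be the ideal generated by the products
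$$\sigma\tau,\qquad\sigma\in I,\quad\tau\in I^{-1},\quad|\sigma|,|\tau|\le1 .$$
It contains a power of $\pi$, so it is closed. Also $\mathfrak t(I)\mathfrak t(I')\subset\mathfrak t(II')$. We will prove:

$(*)$ *There is a nonzero $g_0\in A^\circ$ such that every class in $\operatorname{Div}(A)/r$ contains an $I$ with $g_0\in\mathfrak t(I)$.*

We first deduce the proposition from $(*)$. For $\sigma,\tau$ as above, $I$ is trivial over $D(\sigma\tau)$, so $\sigma^2\tau^2\in\mathfrak c(I)$. Polarising in $\sigma$ and in $\tau$ gives $4g_0^2\in\mathfrak c(I)$. In characteristic two, additivity of squaring gives $g_0^2\in\mathfrak c(I)$. In either case a fixed nonzero $g_1$ lies in all these ideals $\mathfrak c(I)$.

By Theorem 4.3 we can shrink a spray so that $\rho_v^*L\cong L$ for all $L\in\operatorname{Pic}A$ and all $v$. Then $\mathfrak c(I)$ contains every $\rho_v^*g_1$. By Lemma 2.1 it contains a power of $\pi$ independent of $I$.

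*Step 1: a fixed alteration.* Let $X'$ be a connected component of $X_C$. By Elkik's algebraisation theorem [El, Théorème 7 and the remarks following it], $\mathcal O(X')=\widehat Q[1/\pi]$ for a flat finitely presented $C^\circ$-algebra $Q$. Replacing $Q$ by its image in $\widehat Q$, we may take it to be a domain. Descend $Q$ to a flat algebra $Q_0$ over a finitely generated subring $\Lambda_0\subset C^\circ$.

We apply the theorem on log smooth alterations of morphisms, due to de Jong, Gabber, Illusie and Temkin [Te, Theorem 1.2.9]. It gives projective alterations
$$S_1\to\operatorname{Spec}\Lambda_0,\qquad Z_1\to\operatorname{Spec}Q_0$$
with regular sources, and a compatible log smooth morphism $(Z_1,E)\to(S_1,D_1)$. Here $D_1$ and its preimage $E$ are simple normal crossings divisors.

Since $C$ is algebraically closed, the point $\operatorname{Spec}C^\circ$ lifts to $S_1$. Take the $\pi$-adic completion of $Z_1\times_{S_1}\operatorname{Spec}C^\circ$, and replace each affine piece $\operatorname{Spf}B$ by $\operatorname{Spf}B[1/\pi]^\circ$. This is a finite modification, by the Grauert–Remmert theorem [BGR, §6.4]. Let $\mathfrak Z$ be a connected component of the result, and let $\mathcal Z$ be its generic fibre.

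The space $\mathcal Z$ is smooth and connected, and $\mathcal Z\to X'$ is projective, surjective and generically finite. So $\tilde A=\mathcal O(\mathcal Z)$ is a domain, and a finite extension of $\mathcal O(X')$.

*Step 2: transition functions.* Let $\mathcal M\subset\mathcal O_{\mathfrak Z}[1/\pi]^\times$ be the Zariski subsheaf generated by $\mathcal O_{\mathfrak Z}^\times$, by $C^\times$, and by local equations of the components of $E$. We claim that the pullback to $\mathcal Z$ of any $L\in\operatorname{Pic}A$ comes from $H^1(\mathfrak Z,\mathcal M)$.

The pullback of $L$ to $\widehat Q[1/\pi]$ descends to $Q'[1/\pi]$, for some étale $Q$-algebra $Q'$ mapping to $\widehat Q$ [GR, Corollary 5.4.42]. Descend these data to a finitely generated subring $\Lambda\subset C^\circ$ whose spectrum maps to $S_1$. By de Jong's theorem we can enlarge $\Lambda$ so that it is regular, with a simple normal crossings divisor $D$ containing $V(\pi)$ and the preimage of $D_1$.

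Form the fine saturated base change of $(Z_1,E)$ to $(\operatorname{Spec}\Lambda,D)$, and pull it back along the descended étale map. The result $Z_\Lambda$ is log regular, with Zariski charts. Its log structure is trivial on the complement $U$ of the preimage of $D$, and $L$ is defined on $U$. The scheme $Z_\Lambda$ is finite over the ordinary base change and agrees with it away from $D$. Since $\mathcal O_{\mathfrak Z}$ is integrally closed in $\mathcal O_{\mathfrak Z}[1/\pi]$, we get a map $\mathfrak Z\to Z_\Lambda$.

The class group of a log regular local ring is that of its monoid, so it is generated by boundary divisors (see [Is, Main Theorem B]). Hence $Z_\Lambda$ is covered by open sets $\Omega$ such that $L$ is trivial on $\Omega\cap U$. By [Ka, Theorem 11.6], the transition functions lie in the group completion of the log structure. That sheaf is locally generated by units and by equations of the components of $E$ and $D$. Equations of components of $D$ pull back to elements of $C^\times$. This proves the claim.

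*Step 3: finiteness.* The sheaf $\mathcal M/C^\times\mathcal O^\times_{\mathfrak Z}$ is a quotient of a constant sheaf $\mathbb Z^e$. On the noetherian space $\mathfrak Z$, such a sheaf is constructible and has finitely generated cohomology. To see the latter, map it to the flasque direct images of its generic stalks and use noetherian induction.

The sheaf $C^\times\mathcal O^\times_{\mathfrak Z}/\mathcal O_{\mathfrak Z}^\times$ is constant with torsion-free value $|C^\times|$. So its $H^1$ is $H^1(\mathfrak Z,\mathbb Z)\otimes|C^\times|$. Choose Čech cocycles $n_1,\dots,n_m$, on one finite open cover, which generate $H^1(\mathfrak Z,\mathbb Z)$. For $\lambda\in(C^\times)^m$, let $F_\lambda$ be the line bundle on $\mathcal Z$ with cocycle $\prod_j\lambda_j^{n_j}$. These bundles are the fibres of one line bundle $F$ on $\mathcal Z\times(\mathbb G_m^{\rm an})^m$.

Let $\operatorname{Pic}^\tau\mathfrak Z$ be the group of line bundles of degree zero on all proper curves in the special fibre. The quotient $\operatorname{Pic}\mathfrak Z/\operatorname{Pic}^\tau\mathfrak Z$ is finitely generated, by the theorem of the base [Ke, Theorem 1.4]. Together these facts show that
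$$\operatorname{Pic}^\tau\mathfrak Z\times(C^\times)^m\to H^1(\mathfrak Z,\mathcal M)$$
has finitely generated cokernel.

Let $G\subset\operatorname{Div}A$ be the subgroup of those $I$ that admit an isomorphism
$$\iota:I\otimes_A\mathcal O_{\mathcal Z}\cong\mathcal L\otimes F_\lambda,\qquad\mathcal L\in\operatorname{Pic}^\tau\mathfrak Z .$$
By Step 2, $\operatorname{Div}(A)/G$ is finitely generated, so it is finite modulo $r$. It therefore suffices to prove $(*)$ for the classes in $G/r$.

Choose a finite set $\Xi$ of Berkovich points of $\mathcal Z$ mapping onto the Shilov boundary of $\tilde A$. Each $\xi\in\Xi$ restricts to the Gauss norm on $T$, and hence defines an absolute value on $\operatorname{Frac}\tilde A$. This gives a norm on the fibre of $I$ at $\xi$. The fibre of $\mathcal L$ has its model norm. We norm the fibre of $F_\lambda$ using one fixed member of the cover containing the reduction of $\xi$. Let $|\iota|_\xi$ be the resulting operator norm.

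The triples $(I,\log|\lambda|,(\log|\iota|_\xi)_\xi)$ form a subgroup of $G\times\mathbb R^m\times\mathbb R^\Xi$. Choose finitely many triples whose real components span the same real vector space as those of all triples. Subtracting integral multiples of $r$ times these, we find:

*Every class in $G/r$ has a representative for which $\log|\lambda|$ and all $\log|\iota|_\xi$ lie in a fixed bounded set.*

From now on $I$ is such a representative.

*Step 4: bounded sections on $\mathcal Z$.* Let $H$ be a line bundle on $\mathfrak Z$ that is ample on the special fibre. Fujita's vanishing theorem holds for projective schemes over noetherian rings [Ke, Theorem 1.5]. Combine it with Castelnuovo–Mumford regularity and replace $H$ by a power. Then on the special fibre, $\mathcal L\otimes H^n$ is globally generated and has no higher cohomology, for all $\mathcal L\in\operatorname{Pic}^\tau\mathfrak Z$ and $n\ge1$.

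The same holds on $\mathfrak Z$. Indeed, modulo $\pi$ the data descend to a flat scheme over an artinian local ring, where dévissage applies. One then lifts $\pi$-adically.

The products of sections of $\mathcal L\otimes H$ and $\mathcal L^{-1}\otimes H$ generate $H^2$. Take the Koszul complex of finitely many such generators, twisted so that it ends in $H^{2d+4}$. It is exact. Its $j$-th term is a sum of copies of $H^{2d+4-2j}$, which is acyclic for $j\le d+1$. Since $\mathfrak Z$ has cohomological dimension at most $d$, the map
$$\Gamma(H^{2d+2})\otimes\Gamma(\mathcal L\otimes H)\otimes\Gamma(\mathcal L^{-1}\otimes H)\to\Gamma(H^{2d+4})$$
is surjective.

As $\mathcal Z\to X'$ is generically finite, there is a nonzero map $H\to\mathcal O_{\mathfrak Z}$. Apply its powers to a fixed nonzero section of $H^{2d+4}$. We obtain a nonzero element of $\tilde A$, independent of $\mathcal L$, which is a sum of products of sections of $\mathcal L$ and $\mathcal L^{-1}$ over $\mathfrak Z$. These sections have norm at most $1$ at each $\xi$.

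Next, $\lambda$ lies in a fixed closed polyannulus $\Delta$. Choose a nonzero $g'\in\mathcal O(X')$ such that $\mathcal Z\to X'$ is finite over $D(g')$. By GAGA over the affinoid $X'\times\Delta$, some power of $g'$ is a sum of products of global sections of $F$ and $F^{-1}$ on $\mathcal Z\times\Delta$. The norms of these finitely many sections at $\xi$ are bounded uniformly in $\lambda$.

Multiplying the two expressions gives a nonzero $\tilde g\in\tilde A$ and a constant $c$, both independent of $I$, such that
$$\tilde g=\sum_j\tilde\sigma_j\tilde\tau_j,\qquad\tilde\sigma_j\in I\otimes_A\tilde A,\quad\tilde\tau_j\in I^{-1}\otimes_A\tilde A,\quad|\tilde\sigma_j|,|\tilde\tau_j|\le c.$$
Here $|\cdot|=\max_\xi|\cdot|_\xi$ is the supremum norm, extended to $\tilde A\otimes_T\operatorname{Frac}T$ as in Step 0.

*Step 5: descent to $A$.* The finite $\mathcal O(X')$-module $\tilde A$ is generically free. So multiplication by some nonzero $g\in\mathcal O(X')$ on $\tilde A$ factors through a finite free module. Moreover $\mathcal O(X')$ is a summand of $A\widehat\otimes_KC$, and hence of $c_0(A)$. It follows that there are a bounded $A$-linear map $(\ell_n)_n:\tilde A\to c_0(A)$ and a bounded sequence $e_n\in\tilde A$ with
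$$gx=\sum_n\ell_n(x)e_n\qquad(x\in\tilde A).$$
In particular some $\mu$ among the $\ell_n$ satisfies $\mu(g^2\tilde g)\ne0$.

The maps $\ell_n$ extend to $\tilde A\otimes_T\operatorname{Frac}T$ with the same bound, and they send $I^{\pm1}\otimes_A\tilde A$ into $I^{\pm1}$. We obtain a convergent sum
$$\mu(g^2\tilde g)=\sum_{j,n,n'}\mu(e_ne_{n'})\,\ell_n(\tilde\sigma_j)\,\ell_{n'}(\tilde\tau_j).$$
All three factors are bounded independently of $I$. Since $\mathfrak t(I)$ is closed, a fixed power of $\pi$ times $\mu(g^2\tilde g)$ lies in $\mathfrak t(I)$. This proves $(*)$. ∎

## 6. Proof of Theorem A

Let $\mathcal B$ be the motivic localisation of $BGL_r$, a Nisnevich sheaf of spaces on smooth $k$-schemes. We use two theorems.

* $\pi_0(\mathcal B(S))=\mathrm{Vec}_r(S)$ for smooth affine $S$ (Morel; Asok–Hoyois–Wendt [AHW]).
* $\mathcal B$ is connected, and the determinant identifies $\tau_{\le1}\mathcal B$ with $B\mathbb G_m$. For $i\ge2$, the homotopy sheaves $M_i=\pi_i\mathcal B$ are strictly $\mathbb A^1$-invariant [Mo]. They carry an action of $\pi_1\mathcal B=\mathbb G_m$.

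Extend $\mathcal B$ and its Postnikov truncations to regular rings by filtered colimits. Nisnevich excision passes to these colimits. On the small Nisnevich site of a regular ring $B$ we thus get a sheaf with homotopy sheaves $M_i$, together with its Postnikov tower. Also $\pi_0(\mathcal B(B))=\mathrm{Vec}_r(B)$.

The Nisnevich topos of $B$ has homotopy dimension at most $\dim B$ [CM, Theorem 3.18]. So two bundles on $B$ are isomorphic as soon as they are joined by a path in $(\tau_{\le\dim B}\mathcal B)(B)$.

Now let $P$ be projective of rank $r\ge1$ over $B=A\langle t\rangle$, which has dimension $d+1$. By Serre's splitting theorem we may assume $r\le d+1$. Take $a$ as in Theorem 4.3, and take $b$ so that Proposition 5.1 holds for all $r\le d+1$. Tensoring $P$ with a line bundle from $A$ does not affect the assertion. We may therefore assume that $L=\det(P/tP)$ satisfies $\pi^b\in\mathfrak c(L)$.

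Put $P_0=(P/tP)\otimes_AB$. We show by induction on $i\ge1$ that, after the substitution
$$t\mapsto\pi^{a+(i-1)(a+b)}t,$$
the bundles $P$ and $P_0$ are joined by a path in $(\tau_{\le i}\mathcal B)(B)$. For $i=1$ this holds because $\pi^a\in J(\operatorname{Pic})$.

Let $i\ge2$, and suppose that $\gamma$ is such a path at level $i-1$. At $t=0$ the two bundles coincide, so $\gamma$ restricts to a loop. Composing $\gamma$ with the constant extension of the inverse loop, we may assume that this restriction is null-homotopic.

The pair $(P,\gamma)$ is a point in the homotopy fibre of
$$(\tau_{\le i}\mathcal B)(B)\to(\tau_{\le i-1}\mathcal B)(B)$$
over $P_0$. The set of components of this fibre is $H^i(B,M_i(L))$, naturally in the $A$-algebra $B$. The class of $(P,\gamma)$ vanishes at $t=0$. By Corollary 4.4 it vanishes after $t\mapsto\pi^{a+b}t$. This gives a path at level $i$.

Taking $i=d+1$ proves Theorem A with $N=a+d(a+b)$. ∎

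## 7. Continuous K-theory

In this section $K(-)$ denotes nonconnective K-theory. For a ring of definition $R$ of a Tate ring $A$,
$$K^{\rm cont}(A)=\operatorname{cofib}\big(K(R\text{ on }\pi)\to\text{“lim”}_nK(R/\pi^n)\big).$$
Up to weak equivalence this is independent of $R$, and $K_0^{\rm cont}(A)=K_0(A)$ [KST2].

In case (a) of Theorem C, assume that $A$ is a domain and let $R$ be any model. In case (b), let $R$ be a quasi-excellent ring of definition of finite dimension. In both cases $R$ is coherent. Let $\mathcal S$ be the idempotent completion of the stable $\infty$-category $D^b_{\rm coh}(R)/\operatorname{Perf}(R)$.

**Lemma 7.1.** *There is an integer $c$ such that $\pi^c\cdot\mathrm{id}_G=0$ for every object $G$ of $\mathcal S$.*

*Proof.* It suffices to treat objects coming from $D^b_{\rm coh}(R)$. The arguments follow Iyengar and Takahashi [IT].

In case (b), Aoki's theorem [Ao] says that $D^b_{\rm coh}(R)$ has a strong generator $G_0$. That is, every object is built from $G_0$ by finite sums, shifts, summands and a bounded number of cones. In $\mathcal S$, the object $G_0$ is a shift of a high syzygy module, which becomes projective over the regular ring $A$. On this module a power of $\pi$ factors through a free module. So a power of $\pi$ kills $G_0$ in $\mathcal S$. If $x$ and $y$ kill two terms of a triangle, then $xy$ kills the third. The lemma follows.

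In case (a), take $T^\circ\subset R$ and $h$ as in Lemma 2.2. Coherent $T^\circ$-modules have finite projective dimension: a high syzygy is flat over $K^\circ$ with projective special fibre, so it is projective. Hence $R^e=R\otimes^{\mathbb L}_{T^\circ}R$ is bounded, and its higher homotopy groups are killed by a power of $h$.

Clearing denominators in the separability idempotent of $R[1/h]$ gives a bimodule map $R\to\pi_0R^e$ whose composite with multiplication is a power of $h$. After multiplication by a further power of $h$, this map lifts through the finite Postnikov tower of $R^e$. So some $h^m:R\to R$ factors through $R^e$ as a bimodule map.

For every $G\in D^b_{\rm coh}(R)$, the map $h^m\mathrm{id}_G$ therefore factors through the perfect complex $R\otimes^{\mathbb L}_{T^\circ}G$. The ideal of elements of $R$ that kill all objects of $\mathcal S$ is thus nonzero. It is stable under automorphisms of $R$, so it contains a power of $\pi$ by Lemma 2.1. ∎

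Write $NK_n(R)=\ker(K_n(R[t])\to K_n(R))$.

**Proposition 7.2.** *For each $n\in\mathbb Z$ there is an $m$ such that $t\mapsto\pi^mt$ acts as zero on $NK_n(R)$.*

*Proof.* For an idempotent complete $R$-linear stable category $\mathcal C$, put
$$\operatorname{Nil}(\mathcal C)=\mathcal C\otimes_R\operatorname{Perf}(R[u]\text{ on }u).$$
This is the category of pairs $(G,\nu)$, where $\nu$ is a nilpotent endomorphism of $G\in\mathcal C$. The functor $\operatorname{Nil}$ preserves localisation sequences. Let $\operatorname{Nil}_n(\mathcal C)$ be the kernel of the split surjection $K_n(\operatorname{Nil}\mathcal C)\to K_n(\mathcal C)$. Let $[\pi]$ be the endofunctor $(G,\nu)\mapsto(G,\pi\nu)$.

The fundamental theorem gives $NK_n(R)\cong\operatorname{Nil}_{n-1}(\operatorname{Perf}R)$ for $n\ge1$ [We, V.8]. Under this isomorphism, $t\mapsto\pi t$ corresponds to $[\pi]$. To see this, identify $\operatorname{Perf}(\mathbb P^1_R)$ with the category of pairs of maps $x,y:G\to G'$. The isomorphism comes from the localisation sequence
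$$\operatorname{Nil}(\operatorname{Perf}R)\to\operatorname{Perf}(\mathbb P^1_R)\to\operatorname{Perf}(R[t]),$$
whose second functor is $(x,y)\mapsto\operatorname{cone}(x-ty)$. The functor $(x,y)\mapsto(x,\pi y)$ acts on the whole sequence and induces the two operations.

The theorem of the heart [Ba] and Quillen's dévissage give $\operatorname{Nil}_j(D^b_{\rm coh}R)=0$ for $j\ge0$. Hence $\operatorname{Nil}_n(\mathcal S)\to NK_n(R)$ is surjective for $n\ge1$. We show that $[\pi]$ is nilpotent on $\operatorname{Nil}_n(\mathcal S)$.

Consider the forgetful functor
$$\operatorname*{colim}_{[\pi]}\ \prod_{\mathbb N}\operatorname{Nil}(\mathcal S)\longrightarrow\prod_{\mathbb N}\mathcal S.\tag{5}$$
It is essentially surjective. The mapping spectrum from $(G,\nu)$ to $(G',\nu')$ is the fibre of the map
$$\operatorname{map}(G,G')\to\operatorname{map}(G,G'),\qquad\varphi\mapsto\nu'\varphi-\varphi\nu.$$
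The functor $[\pi]$ acts as the identity on the source of this map, and as multiplication by $\pi$ on the target. By Lemma 7.1, $\pi^c$ kills the homotopy groups of the target, even in the product category. So the target vanishes in the colimit, and (5) is an equivalence.

K-theory commutes with filtered colimits, and with products of stable $\infty$-categories by a theorem of Kasprowski and Winges [KW]. Therefore
$$\operatorname*{colim}_{[\pi]}\ \prod_{\mathbb N}\operatorname{Nil}_n(\mathcal S)=0 .$$
If for every $m$ some element $x_m$ survived $[\pi]^m$, then $(x_m)_m$ would be nonzero in this colimit. This proves the proposition for $n\ge1$.

For $n\le0$ we use descending induction. Since $A$ is regular, $NK_n(R)=NK_n(R\text{ on }\pi)$. By Bass's fundamental theorem this is a natural summand of
$$NK_{n+1}(R[x^{\pm1}]\text{ on }\pi)=NK_{n+1}(R\langle x^{\pm1}\rangle\text{ on }\pi)=NK_{n+1}(R\langle x^{\pm1}\rangle).$$
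The first equality is excision for analytic isomorphisms. The ring $R\langle x^{\pm1}\rangle$ satisfies the same hypotheses as $R$. In case (b) this uses Gabber's theorem on adic completions of quasi-excellent rings; see [KST2, §3.1]. ∎

*Proof of Theorem C.* By excision there is a fibre sequence
$$K(R[t]\text{ on }\pi)\to\text{“lim”}_nK((R/\pi^n)[t])\to K^{\rm cont}(A\langle t\rangle).$$
The middle term is pro-homotopy invariant, because $t\mapsto\pi^nt$ equals $t\mapsto0$ modulo $\pi^n$. Each homotopy group of the first term is pro-homotopy invariant, by Proposition 7.2. So (2) is an isomorphism on all homotopy pro-groups.

Both sides of (2) are uniformly bounded below by Weibel vanishing, which is [DYZ, §4.2] in case (a) and [KStT] in case (b). Hence (2) is a weak equivalence [KST2, Lemma 2.8]. ∎

**Corollary 7.3.** *Let $A$ be as in Theorem C. Then $K^{\rm cont}(A)\simeq K^{\rm an}(A)$, and $K^{\rm cont}$ is an $\mathbb A^1$-invariant Nisnevich sheaf on smooth adic spaces over $A$. In case (b), the equivalence*
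$$\Omega^\infty K^{\rm an}_{\ge0}\simeq L_{\rm mot}(\mathbb Z\times BGL)$$
*of [DYZ, §5.1] holds over $A$ without the hypothesis $(\spadesuit)$ on regular models.*

*Proof.* Both classes of rings are stable under passing to smooth affinoid algebras over them. Nisnevich descent is proved in [DYZ, §4.1], and $\mathbb A^1$-invariance is then Theorem C. By induction on the number of variables,
$$K^{\rm cont}(A)\simeq\text{“lim”}_jK^{\rm cont}(A\langle\Delta^p_{\pi^j}\rangle)$$
for every $p$. The realisation over $p$ of the right side is $K^{\rm an}(A)$, by [KST3, Corollary 2.9] and [DYZ, §4.3].

Regular models are used in [DYZ, §5.1] to identify $K_0^{\rm an}(A)$ with $K_0(A)$, and $\Omega^\infty\tau_{\ge1}K^{\rm an}(A)$ with $\text{“lim”}_j|BGL(A\langle\Delta^\bullet_{\pi^j}\rangle)|$. The first identification follows from $K^{\rm an}\simeq K^{\rm cont}$.

For the second, the fibre of $K_{\ge1}(A)\to K^{\rm cont}_{\ge1}(A)$ equals the fibre of $K_{\ge0}(R)\to\text{“lim”}_nK_{\ge0}(R/\pi^n)$. By [KST2, Theorem 6.9], this fibre becomes weakly contractible after realisation over $\Delta^\bullet_{\pi^j}$. Hence
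$$\text{“lim”}_j|K_{\ge1}(A\langle\Delta^\bullet_{\pi^j}\rangle)|\simeq\tau_{\ge1}K^{\rm an}(A).$$
Finally, the map $|BGL|\to|BGL^+|$ on these simplicial rings is acyclic. Its source has abelian fundamental group, because elementary matrices are homotopic to the identity. So it is an equivalence. ∎

## 8. Proof of Theorem D

Let $O=\mathbb C[[\pi]]$ and
$$B_n=O[x_n,y_n]/(y_n^2-x_n^3-\pi^{6n}),\qquad n\ge1 .$$
Localise the tensor product $\bigotimes_nB_n$, taken over $O$, at the complement of the union of the primes $\mathfrak p_n=(\pi,x_n,y_n)$. Let $R$ be the $\pi$-adic completion, and put $A=R[1/\pi]$.

The ring $R/\pi$ is Hochster's example [Ho]. It is a one-dimensional noetherian domain whose maximal ideals are the $\mathfrak p_n$. So $R$ is a noetherian domain of dimension two. Its completion at $\mathfrak p_n$ is
$$R_n=O_n[[x,y]]/(y^2-x^3-\pi^{6n}),$$
where $O_n$ is a complete discrete valuation ring with uniformiser $\pi$. By the Jacobian criterion $R_n[1/\pi]$ is regular, so $A$ is regular.

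Since $R/\pi$ is Jacobson, a maximal ideal of a rational localisation of $A$ lies over a maximal ideal of $A$, with the same completed local ring. So the adic spectrum of $A$ is regular too.

Over $\mathbb C((\pi))$, the elliptic curve $E_n:y^2=x^3+\pi^{6n}$ is isomorphic to $y'^2=x'^3+1$, via $x=\pi^{2n}x'$ and $y=\pi^{3n}y'$. Let $p:\mathbb B^1\to E_n^{\rm an}$ send $t$ to the point with formal parameter $-x'/y'=\pi t$. The ideal of the graph of $p$ is a line bundle on $E_n^{\rm an}\times\mathbb B^1$. Pull it back through $\widehat B_n[1/\pi]\to A$ to get $L_n\in\operatorname{Pic}A\langle t\rangle$. Since $p(0)$ is the point at infinity, $L_n$ is trivial at $t=0$.

Let $m<n-1$. Then $p(\pi^m)=(x_0,y_0)$ with $x_0,y_0\in\pi O$. Suppose that $L_n$ were trivial at $t=\pi^m$. Then the prime $\mathfrak q=(x-x_0,y-y_0)$ of $R_n$ would become principal after inverting $\pi$. As $\pi$ is a prime element of $R_n$, the ideal $\mathfrak q$ would itself be principal. But $R_n/\mathfrak q=O_n$ is a discrete valuation ring, so $R_n$ would be regular. This is false.

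Thus no single substitution $t\mapsto\pi^mt$ makes all the $L_n$ constant. Taking determinants shows that
$$K_0(A)\to\text{“lim”}_{t\mapsto\pi t}\ K_0(A\langle t\rangle)$$
is not a pro-isomorphism. Since $K_0^{\rm cont}=K_0$, this proves Theorem D. ∎
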